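\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}
\newcommand{\Top}{{\textstyle\int}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[A Burnside formula in positive characteristic]
{A Burnside formula for Hurwitz numbers\\ in positive characteristic}
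\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a character formula for the double Hurwitz numbers of the
projective line in odd characteristic $p$, valid in every genus and degree.
The partitions in Burnside's formula are replaced by $p$-cores carrying
$p$-ribbons at complex positions. The positions that contribute are the
critical points of the continued dimension function, taken after a small
perturbation and weighted by the inverse Hessian. We also determine the
analogue of the Lambert curve in characteristic $3$.
\end{abstract}

\subjclass[2020]{14H30, 14N10, 14G17; 05E05, 20C30, 82B23}

\maketitle
\allowdisplaybreaks
\tableofcontents

\section{Introduction}
\label{sect:intro}

In this paper we count covers of the projective line in characteristic $p$
by \emph{critical points of the dimension formula} for the symmetric group.
Let $\mu$ and $\nu$ be partitions of $d\ge1$. Consider the possibly
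disconnected covers of $\bP^1$ with profile $\mu$ over $0$, profile $\nu$ over
$\infty$, and simple ramification over $r$ other given points, each counted
with the weight $1/|\Aut|$. Over $\bC$ their number is given by Burnside's
formula
\begin{equation}
\label{eq:burnside}
h_r(\mu,\nu)=\sum_{|\lambda|=d}
\frac{\chi^\lambda(\mu)\,\chi^\lambda(\nu)}{z_\mu z_\nu}\;c(\lambda)^r,
\end{equation}
where $z_\mu=|\Aut(\mu)|\prod\mu_i$ and $c(\lambda)$ is the sum of the contents
of the boxes of $\lambda$. Now let $p$ be an odd prime. We call a partition
\emph{tame} if none of its parts is divisible by $p$. For tame $\mu$ and $\nu$,
let $h^{(p)}_r(\mu,\nu)$ be the number of separable covers of the same type in
characteristic $p$, with generic branch points.

Every partition of $d$ is obtained from a $p$-core $\kappa$ by adding
$w=(d-|\kappa|)/p$ ribbons of length $p$. Define the \emph{position} of a ribbon
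to be the mean content of its boxes divided by $p$. Exactly $p$ ribbons can be
added to $\kappa$. Their positions $a_1,\dots,a_p$ lie in $\frac1p\bZ$ and are
distinct modulo $\bZ$. Put $Q_\kappa(x)=\prod_j(x-a_j)$. For
$x=(x_1,\dots,x_w)\in\bC^w$ we define
\begin{align}
\label{eq:content}
c(\kappa,x)&=c(\kappa)+p^2(x_1+\dots+x_w),\\
\label{eq:dim}
\frac{\dim(\kappa,x)}{d!}&=\frac{\dim\kappa}{|\kappa|!}\,
\prod_{i=1}^w\frac{1}{p^p\,Q_\kappa(x_i)}\,
\prod_{i<j}\frac{(x_i-x_j)^2}{(x_i-x_j)^2-1}.
\end{align}
These are the content and the dimension of ``$\kappa$ with $w$ ribbons at the
positions $x_i$.'' In (\ref{eq:chi}) we define a class function
$\chi^{\kappa,x}$ on $S_d$. It is an explicit rational function of $x$, and its
value at the identity is (\ref{eq:dim}).

By a \emph{critical point} we always mean a nondegenerate one, at which no factor
of (\ref{eq:dim}) is zero or infinite, taken up to permutation of the $x_i$. For
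$w=0$ there is one critical point, with Hessian $1$. To account for critical
points that are degenerate or hidden on the excluded hyperplanes, we perturb
$\log\dim$ to
$$
\Phi_{t,\epsilon}(\kappa,x)=\log\dim(\kappa,x)
+\sum_{i=1}^w\big(tx_i-\log U(\epsilon x_i)\big),
$$
where $U$ is a polynomial with $U(0)\neq0$. Our main result is as follows.

\begin{thm}
\label{thm:main}
Let $p$ be an odd prime and $d\ge1$. There is a polynomial $U$, whose roots are
positive integers, such that for all $r\ge0$ and all tame partitions $\mu,\nu$ of
$d$,
\begin{equation}
\label{eq:main}
h^{(p)}_r(\mu,\nu)=\lim_{t\to0^+}\lim_{\epsilon\to0^+}
\sum_{\kappa}\sum_{x}
\frac{\chi^{\kappa,x}(\mu)\,\chi^{\kappa,x}(\nu)}{z_\mu z_\nu}\cdot
\frac{c(\kappa,x)^r}{\Hess\Phi_{t,\epsilon}(\kappa,x)} .
\end{equation}
Here $\kappa$ runs over the $p$-cores with $d-|\kappa|\in p\bZ_{\ge0}$, the point
$x$ runs over the critical points of $\Phi_{t,\epsilon}(\kappa,\cdot)$ with
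$|c(\kappa,x)|\le d^2$, and $\Hess$ is the Hessian determinant in $x$.

The total number of critical points of the unperturbed functions
$\log\dim(\kappa,\cdot)$ is at most the number of tame partitions of $d$. Whenever
the two numbers agree, {\rm(\ref{eq:main})} holds with $t=\epsilon=0$.
\end{thm}

For the simple Hurwitz numbers, where $\mu=\nu=(1^d)$, the first factor of the
summand is $(\dim(\kappa,x)/d!)^2$. The answer then involves nothing but
(\ref{eq:content}) and (\ref{eq:dim}). For example, in characteristic $3$ and for
even $r>0$,
\begin{equation}
\label{eq:example}
h^{(3)}_r(1^6,1^6)=\frac{57^{r/2}}{21888}+\frac{25^{r/2}}{3200}
+\frac{21^{r/2}}{2016}.
\end{equation}

The theorem shows what takes the place of the irreducible representations of
$S_d$ in the Hurwitz theory of characteristic $p$. The integers $c(\lambda)$
become algebraic numbers such as $\sqrt{57}$. It also joins the two
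characteristics in one family. If $t\to0$ is replaced by $t\to\infty$, the proof
shows that the right-hand side of (\ref{eq:main}) becomes (\ref{eq:burnside}).

Our starting point is the cut-and-join equation of Hurwitz, Goulden, Jackson and
Vakil \cite{H,GJ,V}, whose Laplace transform is the subject of Mulase and Zhang
\cite{MZ}. Its usual derivation rests on the presentation of the fundamental
group, which is not available in characteristic $p$. We replace that step by a
maximum principle on a Berkovich curve. The resulting equation is not diagonalized
by Schur functions, and most of the paper is devoted to solving it.

Fulton \cite{F} proved that the simple Hurwitz numbers are unchanged when $p>d$.
For $p\le d$ the exact results known to us concern special families. They include
Osserman's three-point covers of genus $0$ \cite{Os}, and the four-point covers of
genus $0$ and degree $p$ counted by Bouw and Osserman \cite{BO} with the help of
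Wewers' theory \cite{W}.

Several of our tools come from elsewhere. The degeneration in
Section~\ref{sect:CAJ} is the one behind tropical Hurwitz numbers \cite{CJM}, and
the reduction of differential forms is taken from \cite{BT,T}. Our critical point
equations are a limit, at the free fermion point, of the Bethe equations of the
quantum intermediate long wave hierarchy. Those equations were proposed by Litvinov
\cite{L} and by Nekrasov and Okounkov, and are derived in \cite{FJMM,LV}. That the
norm of a Bethe vector is a Hessian is a principle going back to Gaudin
(see \cite{MV}), and our proof of it follows the method of Korepin \cite{Ko}. Since
our parameters are not generic, we prove all that we need about Bethe vectors
directly.

Section~\ref{sect:Hurwitz} fixes the notation, and Section~\ref{sect:CAJ} derives
the cut-and-join equation in characteristic $p$. In Section~\ref{sect:ribbons} we
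construct $\chi^{\kappa,x}$ and compute its dimension. Section~\ref{sect:eigen}
shows that critical points give orthogonal eigenvectors of the cut-and-join
operator. In Section~\ref{sect:proof} we show that there are enough of them, which
proves Theorem~\ref{thm:main}. The last section contains examples and the Lambert
curve.

\section{Hurwitz numbers in characteristic $p$}
\label{sect:Hurwitz}

Let $F$ be an algebraically closed field of odd characteristic $p$, and let
$v_1,\dots,v_r\in F$ be algebraically independent over $\mathbb F_p$. A
\emph{Hurwitz cover} of type $(\mu,\nu)$ is a finite separable morphism
$f:C\to\bP^1_F$ from a smooth projective curve, not necessarily connected, with
profile $\mu$ over $0$, profile $\nu$ over $\infty$, profile $(2,1,\dots,1)$ over
each $v_i$, and no other ramification. For tame $\mu,\nu$ we put
$$
h^{(p)}_r(\mu,\nu)=\sum_f\frac1{|\Aut(f)|}.
$$
The tame fundamental group is finitely generated and is unchanged by extensions of
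algebraically closed fields. So the sum is finite and does not depend on the
choices.

Let $\Lambda=\bC[\bp_1,\bp_2,\dots]$ be the ring of symmetric functions, with the
bilinear form $\la\bp_\mu,\bp_\nu\ra=z_\mu\delta_{\mu\nu}$. The cut-and-join
operator
$$
K=\frac12\sum_{\alpha,\beta\ge1}\left((\alpha+\beta)\bp_\alpha\bp_\beta
\frac{\partial}{\partial\bp_{\alpha+\beta}}
+\alpha\beta\,\bp_{\alpha+\beta}
\frac{\partial^2}{\partial\bp_\alpha\partial\bp_\beta}\right)
$$
acts on Schur functions by $Ks_\lambda=c(\lambda)s_\lambda$. Thus
(\ref{eq:burnside}) says that
$z_\mu z_\nu h_r(\mu,\nu)=\la\bp_\mu,K^r\bp_\nu\ra$. Let $\Lambda'$ be the span of
the $\bp_\mu$ with $\mu$ tame, let $\Pi$ be the orthogonal projection onto
$\Lambda'$, and define
$$
K_p=\Pi K|_{\Lambda'}.
$$

For $r\le1$ the covers can be listed. A connected cover of genus $g$ with $n\ge2$
points over $\{0,\infty\}$ has $2g-2+n$ simple ramification points. If it has
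none, it is $f=z^m$. If it has one, then $f^{\pm1}=az^\alpha(z-1)^\beta$. The
critical point is $\alpha/(\alpha+\beta)$, and $a$ is determined by the critical
value. When $\alpha$, $\beta$, $\alpha+\beta$ and $m$ are prime to $p$, this list
and the automorphism groups are the same as over $\bC$. Hence
\begin{equation}
\label{eq:initial}
h_r^{(p)}(\mu,\nu)=h_r(\mu,\nu)\qquad(r\le1;\ \mu,\nu\text{ tame}).
\end{equation}

\section{The cut-and-join equation}
\label{sect:CAJ}

Let $r\ge2$. We take $F$ to be complete for a nontrivial non-archimedean absolute
value, and choose the branch points with $|v_1|<\dots<|v_r|$. Let $f:C\to\bP^1$ be
a connected component of a Hurwitz cover with tame profiles. The form
$$
\omega=df/f
$$
has simple poles at the zeros and poles of $f$, with residues in
$\mathbb F_p^\times$. Its zeros are simple, and they are the ramification points
over the $v_i$.

Let $\Gamma$ be a skeleton of the Berkovich curve $C\setminus f^{-1}\{0,\infty\}$
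that has no leaf of genus $0$ \cite{BPR}. It is a metric graph with an infinite leg
for each puncture, and its complement is a disjoint union of open discs. Since
$|f|$ is constant on each disc and the $|v_i|$ are distinct, the zeros of $\omega$
retract to \emph{distinct} points of $\Gamma$.

Put $\Delta=-\log\|\omega\|$, where $\|\cdot\|$ is the K\"ahler norm. This function
is continuous and piecewise linear on $\Gamma$ \cite[Theorem~8.1.6]{T}. It is
nonnegative because $\|df\|\le|f|$, and it vanishes far out on the legs. Let $y$ be
a point of type $2$, with residue curve $C_y$ of genus $g_y$. If $e\in F$ satisfies
$|e|=\|\omega\|_y$, then $\omega/e$ reduces to a nonzero rational form $\omega_y$ on
$C_y$. By \cite[Lemma~3.3.2]{BT}, the slope of $\Delta$ in the direction
corresponding to $P\in C_y$ is
\begin{equation}
\label{eq:slope}
1+\ord_P\omega_y .
\end{equation}
If that direction leads into one of the discs, $\ord_P\omega_y$ is the number of
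zeros of $\omega$ in the disc.

Suppose that $\Delta(y)>0$. We claim that $\omega_y$ is exact. Choose
$z\in F(C)$ of norm $1$ at $y$ whose reduction is not a $p$-th power. Then
$\|dz\|_y=1$, and $1,z,\dots,z^{p-1}$ is an orthonormal basis of $F(C)$ over
$F(C)^p$. So the Cartier operator commutes with reduction. It sends $\omega/e$ to
$\omega/e^{1/p}$, whose norm is less than $1$, and therefore kills $\omega_y$. This
proves the claim. An exact form has no simple pole, so no slope of $\Delta$ at $y$
is zero.

Assume now that $\Delta$ has a positive maximum on $\Gamma$, at a point $y$ of type
$2$ and valence $n_y\ge1$. All slopes along $\Gamma$ at $y$ are then negative. By
(\ref{eq:slope}), $\omega_y$ has $n_y$ poles of order at least $2$, and its zeros
have total order at most $1$. Thus
$$
2g_y-2\le1-2n_y.
$$
This forces $g_y=0$ and $n_y=1$, contrary to the choice of $\Gamma$. We conclude
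that $\Delta=0$ on $\Gamma$.

Applying (\ref{eq:slope}) again, we see that $2g_y-2+n_y$ is the number of zeros of
$\omega$ that retract to $y$. So every point of type $2$ in $\Gamma$ that lies over
the open annulus $A=\{|v_{r-1}|<|v|<|v_r|\}$ has genus $0$ and valence $2$, and
$f^{-1}(A)$ is a disjoint union of open annuli. On each of them $f=az^m(1+g)$ with
$|g|<1$, and $\|\omega\|=1$ gives $p\nmid m$. After a change of coordinate,
$f=z^m$.

Over $A$, every Hurwitz cover is therefore a disjoint union of Kummer covers, whose
degrees form a tame partition $\lambda$. We cut the cover along $A$ and extend each
half by Kummer covers of discs. By rigid GAGA this gives a cover of type
$(\mu,\lambda)$ branched at $v_1,\dots,v_{r-1}$, a cover of type $(\lambda,\nu)$
branched at $v_r$, and an isomorphism between their restrictions to $A$.
Conversely, such data glue to a Hurwitz cover, and the two constructions are inverse
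equivalences of groupoids. There are $z_\lambda$ choices of the isomorphism. Hence
$$
h_r^{(p)}(\mu,\nu)=\sum_{\lambda\text{ tame}}
h_{r-1}^{(p)}(\mu,\lambda)\,z_\lambda\,h_1^{(p)}(\lambda,\nu).
$$
Together with (\ref{eq:initial}), this gives the equation we have to solve.

\begin{prop}[Cut-and-join equation]
\label{prop:caj}
For tame $\mu$ and $\nu$,
$$
z_\mu z_\nu\,h_r^{(p)}(\mu,\nu)=\la\bp_\mu,K_p^{\,r}\,\bp_\nu\ra .
$$
\end{prop}

\section{Ribbons at complex positions}
\label{sect:ribbons}

We use the infinite wedge space (see \cite{OP}). Given real numbers
$a=(a_1,\dots,a_N)$, take basis vectors $v_k$ indexed by the disjoint union of $N$
\emph{runners} $a_j-\half+\bZ$. Put $Xv_k=kv_k$ and $Tv_k=v_{k+1}$, where $T$
preserves each runner. The vacuum $|0\ra$ is the wedge product of the $v_k$ with
$k<a_j$ on the $j$-th runner. The Fock space $\cF(a)=\bigoplus_w\cF_w(a)$ has an
orthonormal basis of wedges indexed by $N$-tuples of partitions, $w$ being the total
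number of boxes.

For $n\ne0$ let $\alpha_n$ be the derivation of the wedge product induced by
$T^{-n}$. Let $H$ be the diagonal operator induced by $X^2/2$, normalized by
$H|0\ra=0$. A box of content $k$ on the $j$-th runner contributes $a_j+k$ to $H$.
The adjoint of $\alpha_n$ is $\alpha_{-n}$, and for $m,n\ge1$
\begin{equation}
\label{eq:commutators}
[\alpha_n,\alpha_{-m}]=Nn\,\delta_{nm},\qquad
[[H,\alpha_1],\alpha_n]=n\,\alpha_{n+1}.
\end{equation}
We put $\Omega=\sum_{n\ge1}\alpha_{-n}\alpha_n$.

If $a_1,\dots,a_p$ are the roots of $Q_\kappa$, we write $\cF(\kappa)$ for $\cF(a)$.
Identifying $s_\lambda$ with the wedge of the $v_k$ for
$k=(\lambda_i-i+\half)/p$, we obtain the decomposition by cores and quotients
\cite[I.1]{Mac},
\begin{equation}
\label{eq:blocks}
\Lambda=\bigoplus_\kappa\cF(\kappa),\qquad
K|_{\cF(\kappa)}=c(\kappa)+p^2H,\qquad \Lambda'=\ker\Omega .
\end{equation}
The last equality holds because $\alpha_{-n}$ is multiplication by $\bp_{pn}$.

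Let $\cA=\bC[\theta_1,\dots,\theta_w]/(\theta_1^2,\dots,\theta_w^2)$, a commutative
algebra, and let $\Top$ denote the coefficient of $\theta_1\cdots\theta_w$. For
generic $q_i\in\bC$ and positive integers $n_i$, the equations
\begin{equation}
\label{eq:W}
W(k)=1+\sum_{i=1}^w\frac{\xi_i}{q_i-k},\qquad
\xi_i=\theta_iT^{n_i}\,W(q_i+n_i)
\end{equation}
have a unique solution $\xi_i\in\cA[T]$. Iteration gives it as a sum over sequences
of distinct indices:
\begin{equation}
\label{eq:chains}
W(k)=1+\sum_{m\ge1}\sum_{i_1,\dots,i_m}
\frac{\theta_{i_1}\cdots\theta_{i_m}\,T^{n_{i_1}+\dots+n_{i_m}}}
{(q_{i_1}-k)\prod_{s=2}^m(q_{i_s}-q_{i_{s-1}}-n_{i_{s-1}})}.
\end{equation}
Let $\widehat W$ be the operator that replaces every factor $v_k$ of a wedge by
$W(k)v_k$. The factors lying deep enough on each runner may be left unchanged
without affecting the result, so this is a finite computation.

For a basis wedge $\mathbf v$, the vector $\widehat W\mathbf v$ is a rational
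function of $q_1$, and its terms containing $\theta_1$ vanish at $q_1=\infty$. By
(\ref{eq:chains}) it has only simple poles, of two kinds.
\begin{enumerate}
\item At $q_1=k$, where $v_k$ is a factor of $\mathbf v$. The residue is
$\theta_1\widehat W'\mathbf v'$. Here $W'$ is formed without the index $1$, and
$\mathbf v'$ is $\mathbf v$ with $v_k$ replaced by $v_{k+n_1}$. If several runners
contain $k$, their residues are added.
\item At $q_j=q_i+n_i$, where $i\ne j$ and $1\in\{i,j\}$. The coefficient of
$1/(q_j-q_i-n_i)$ in $\Top\widehat W\mathbf v$ is the same expression with the pairs
$(q_i,n_i)$ and $(q_j,n_j)$ joined into the single pair $(q_i,n_i+n_j)$.
\end{enumerate}

Except in the next proof, we take $n_i=1$ and $q_i=x_i-\half$. Define
$$
\Psi(x)=\widehat W|0\ra,\qquad \psi(x)=\Top\Psi(x)\in\cF_w(a).
$$
We call $x$ \emph{admissible} if $x_i\ne a_j$ for all $i,j$, and
$x_i-x_j\notin\{0,\pm1\}$ for $i\ne j$. The residue in (1) vanishes when $v_{k+1}$
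is already a factor of $\mathbf v$. So $\Psi$ is regular at every admissible point.
For $\cF(a)=\cF(\kappa)$ we define the \emph{continued character}
\begin{equation}
\label{eq:chi}
\chi^{\kappa,x}(\mu)=\la\psi(x),\bp_\mu\ra .
\end{equation}
For $w=1$ it is $\sum_j\pm\chi^{\lambda_j}/(x-a_j)$, where $\lambda_j$ is $\kappa$
with the ribbon at $a_j$ added and the sign is that of the Murnaghan--Nakayama rule.

\begin{prop}
\label{prop:dim}
We have $\chi^{\kappa,x}(1^d)=\dim(\kappa,x)$.
\end{prop}

\begin{proof}
For any partition $\lambda$ put $l_i=\lambda_i-i+\half$, and let $M$ be large.
Frobenius' formula reads
$$
\la s_\lambda,e^{\bp_1}\ra=\frac{\dim\lambda}{|\lambda|!}
=\frac{\prod_{i<j\le M}(l_i-l_j)}{\prod_{i\le M}\Gamma(l_i+M+\half)}.
$$
Define
$$
A(q)=\frac{\prod_{i\le M}(pq-l_i)}{\Gamma(pq+M+\half)},\qquad
R_n(q)=\frac{A(q+n)}{A(q)}.
$$
Then $R_n$ is a rational function, independent of $M$, that vanishes at infinity.
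Its poles are simple and lie among the $k$ for which $v_k$ is a factor of
$s_\lambda$. By Frobenius' formula its residue at $k$ is
$n\la\mathbf v',e^{\bp_1}\ra/\la s_\lambda,e^{\bp_1}\ra$, where $\mathbf v'$ is
$s_\lambda$ with $v_k$ replaced by $v_{k+n}$. We prove by induction on $w$ that for
all $\lambda$ and all $n_i$,
\begin{equation}
\label{eq:cauchy}
\la\Top\widehat Ws_\lambda,e^{\bp_1}\ra=\la s_\lambda,e^{\bp_1}\ra\,
\prod_{i=1}^wR_{n_i}(q_i)\cdot\det\left(\frac1{q_i+n_i-q_j}\right).
\end{equation}
Both sides vanish at $q_1=\infty$, so it is enough to compare their residues in
$q_1$. At $q_1=k$, passing from $s_\lambda$ to a nonzero $\mathbf v'$ multiplies
$R_{n_j}(q_j)$ by
$$
\frac{(q_j-k)(q_j+n_j-k-n_1)}{(q_j-k-n_1)(q_j+n_j-k)}.
$$
This is the factor of the Cauchy determinant that belongs to the pair $(1,j)$, so
the residues agree by (1). At $q_j=q_i+n_i$, the coefficient of $1/(q_j-q_i-n_i)$ in
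the determinant is the determinant of the joined data, and
$R_{n_i}(q_i)R_{n_j}(q_j)=R_{n_i+n_j}(q_i)$. So these residues agree by (2). This
proves (\ref{eq:cauchy}).

For a core, the product defining $R_1$ telescopes on each runner and gives
$R_1(x-\half)=1/(p^pQ_\kappa(x))$. Cauchy's evaluation of the determinant now turns
(\ref{eq:cauchy}) into (\ref{eq:dim}).
\end{proof}

\section{Critical points as eigenvectors}
\label{sect:eigen}

In this section $a=(a_1,\dots,a_N)$ is arbitrary. Put
$$
b(x)=\sum_{j=1}^N\frac1{x-a_j},\qquad
\varphi(x)=\frac1{x-1}-\frac2x+\frac1{x+1},\qquad |x|=x_1+\dots+x_w,
$$
and consider the equations
\begin{equation}
\label{eq:bethe}
B_i(x):=b(x_i)+\sum_{l\ne i}\varphi(x_i-x_l)=t\qquad(i=1,\dots,w).
\end{equation}
When $a$ is the list of roots of $Q_\kappa(x)U(\epsilon x)$, we have
$\partial\Phi_{t,\epsilon}/\partial x_i=t-B_i$. In that case (\ref{eq:bethe}) is the
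critical point equation.

We first find two linear equations for $\Psi(x)$ that hold for all admissible $x$.
By continuity we may assume that $x$ is generic. We use the uniqueness argument
familiar from Baker--Akhiezer functions \cite{Kr}. Since the $\theta_i$ are
nilpotent,
\begin{equation}
\label{eq:unique}
g(k)=g_\infty+\sum_i\frac{\eta_i}{q_i-k}\quad\text{and}\quad
\eta_i=\theta_iT\,g(q_i+1)\qquad\text{imply}\qquad g=g_\infty W.
\end{equation}
Define two derivations of $\cA$ by
$$
\cE\theta_i=x_i\theta_i,\qquad
\delta\theta_i=\theta_i\sum_{l\ne i}\varphi(x_l-x_i)\,\theta_l .
$$
Write $\partial=T\frac{\partial}{\partial T}$, and put $\sigma=\sum_i\xi_i$ and
$u=\partial\sigma=\sum_{n\ge1}u_nT^n$.

Take $g=(\cE-k\partial-\half\partial^2)W(k)$. It has the shape required in
(\ref{eq:unique}), with $g_\infty=u$. Because $x_i=q_i+\half$,
$$
\eta_i=(\cE-q_i\partial-\half\partial^2)\big(\theta_iT\,W(q_i+1)\big)
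=\theta_iT\,g(q_i+1).
$$
Hence $g=uW$. Now $(k\partial+\half\partial^2)W(k)\,v_k=[X^2/2,W]v_k$, where $W$
denotes the operator $v_k\mapsto W(k)v_k$. Passing to the wedge product, we obtain
\begin{equation}
\label{eq:heat}
\cD\Psi=0,\qquad\text{where }\cD=\cE-H-\sum_{n\ge1}u_n\alpha_{-n}.
\end{equation}

Next put $h_l(k)=\frac1{q_l-k}-\frac1{q_l+1-k}$ and $h=\sum_l\theta_lh_l$, and take
$$
g=T^{-1}\big(W(k)-W(k-1)\big)-h(k)W(k)-\delta W(k).
$$
The poles at $k=q_i+1$ cancel by (\ref{eq:W}). There is no double pole, since
$\theta_i\xi_i=0$. We have $g_\infty=0$, and
\begin{align*}
\eta_i&=T^{-1}\xi_i-(\theta_iW)(q_i)-\xi_i\sum_{l\ne i}\theta_lh_l(q_i)-\delta\xi_i,\\
\theta_iT\,g(q_i+1)&=T^{-1}\xi_i-(\theta_iW)(q_i)
-\xi_i\sum_{l\ne i}\theta_lh_l(q_i+1)-\theta_iT\,\delta W(q_i+1).
\end{align*}
These are equal, because $h_l(q_i+1)-h_l(q_i)=\varphi(x_l-x_i)$. Hence $g=0$. The
coefficient of $1/k$ at infinity gives $\delta\sigma=0$, so $\delta u_n=0$. The
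identity $g=0$ itself says that
$$
T^{-1}Wv_k=(\delta W)v_k+Wv_{k-1}+h(k)Wv_k .
$$
Apply this to the factors of $\Psi$ with $k_0\le k<a_j$ on the $j$-th runner, where
$k_0\ll0$ and the deeper factors are left equal to $v_k$. The term $Wv_{k-1}$
survives only for $k=k_0$, where it contributes the scalar
$\sum_i\theta_i/(q_i+1-k_0)$. The sum of this scalar and the $h(k)$ telescopes to
$\sum_i\theta_i/(x_i-a_j)$. Therefore
\begin{equation}
\label{eq:alpha1}
\alpha_1\Psi=\beta_1\Psi,\qquad\text{where }\beta_1=\sum_ib(x_i)\theta_i+\delta .
\end{equation}

Define further operators on $\cA$ by
\begin{equation}
\label{eq:beta}
n\,\beta_{n+1}=[[\cE,\beta_1],\beta_n].
\end{equation}
They make sense for arbitrary values $b(x_1),\dots,b(x_w)$, and we write
$\beta_n[b]$ to show the dependence. By induction $\beta_n[b]=b_n[b]+\delta_n$, where
$b_n[b]\in\cA$ is linear in $b$, and $\delta_n$ is a derivation independent of $b$.
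Both raise the degree in $\theta$ by $n$.

\begin{lem}
\label{lem:alpha}
For all $n\ge1$ we have $\alpha_n\Psi=\beta_n\Psi$ and $b_n[1]=u_n$.
\end{lem}

\begin{proof}
For a single runner with $a_1\to\infty$, the expansion $W(k)=1-\sigma/k+O(k^{-2})$
gives
\begin{equation}
\label{eq:far}
\Psi=|0\ra-\frac1{a_1}\sum_m\frac{u_m}m\,\alpha_{-m}|0\ra+O(a_1^{-2}),\qquad
b(x_i)=-\frac1{a_1}+O(a_1^{-2}).
\end{equation}
Suppose that $\alpha_n-\beta_n$ kills $\Psi$ for every $a$. By (\ref{eq:heat}),
(\ref{eq:alpha1}) and $\delta u_m=0$, so does
$$
[\cD,\alpha_1-\beta_1]=-[\cE,\beta_1]-[H,\alpha_1]+Nu_1 .
$$
Taking the commutator of these two operators and using (\ref{eq:commutators}), we get
$$
\alpha_{n+1}\Psi=\Big(\beta_{n+1}+\frac Nn\,\delta_nu_1\Big)\Psi .
$$
The element $\delta_nu_1$ does not depend on $a$, and the limit of (\ref{eq:far})
shows that it is zero. This proves the first assertion by induction. The second is
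the coefficient of $a_1^{-1}|0\ra$ in the first, again by (\ref{eq:far}).
\end{proof}

Equation (\ref{eq:bethe}) says exactly that $\Top\circ\beta_1[b-t]=0$. Since
$\Top\circ\cE=|x|\,\Top$, the recursion (\ref{eq:beta}) then gives
$\Top\circ\beta_n[b-t]=0$ for all $n$. By Lemma~\ref{lem:alpha} this means
\begin{equation}
\label{eq:onshell}
\Top\beta_n[b]f=t\,\Top u_nf\qquad\text{for all }f\in\cA.
\end{equation}
So $\alpha_n\psi=t\Top u_n\Psi$. On the other hand, (\ref{eq:heat}) gives
$H\psi+\sum_n\alpha_{-n}\Top u_n\Psi=|x|\psi$. We have obtained the following.

\begin{prop}
\label{prop:eigen}
Let $x$ be an admissible solution of {\rm(\ref{eq:bethe})}. If $t\ne0$, then
$$
(H+t^{-1}\Omega)\,\psi(x)=|x|\,\psi(x).
$$
If $t=0$ and $\cF(a)=\cF(\kappa)$, then $\psi(x)\in\Lambda'$ and
$K_p\psi(x)=c(\kappa,x)\psi(x)$.
\end{prop}

We now compute the scalar products of these vectors.

\begin{prop}
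\label{prop:norm}
Let $x$ and $y$ be admissible solutions of {\rm(\ref{eq:bethe})} with the same $t$.
Then $\la\psi(x),\psi(y)\ra=0$ unless $y$ is a permutation of $x$, and
$$
\la\psi(x),\psi(x)\ra=\det\left(-\frac{\partial B_i}{\partial x_l}\right).
$$
\end{prop}

\begin{proof}
We mark with a prime the objects attached to $y$, which are formed with a second
copy $\cA'$ of $\cA$. For arbitrary admissible $x$ and $y$, put
$S=\la\Psi(x),\Psi'(y)\ra\in\cA\otimes\cA'$. Since $H$ is symmetric, (\ref{eq:heat})
and Lemma~\ref{lem:alpha} give
\begin{equation}
\label{eq:S}
(\cE-\cE')S=\sum_{n\ge1}(u_n\beta_n'-u_n'\beta_n)S .
\end{equation}
For generic $x,y$ this determines $S$ recursively from its constant term $1$. It
expresses $S$ as a universal polynomial in the $2w$ quantities $\mathsf b_i=b(x_i)$
and $\mathsf b_i'=b(y_i)$, with coefficients rational in $x,y$. From now on we treat
these quantities as independent variables.

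The coefficients are regular wherever the $x_i$ and $y_j$ are $2w$ distinct numbers
with $x_i-x_l\ne\pm1$ and $y_i-y_l\ne\pm1$. Indeed, the actual scalar product is
regular there for generic $a$. Moreover, for $N=2w$ the map
$a\mapsto(\mathsf b,\mathsf b')$ has a Jacobian that is not identically zero.

Consider a generic point of the hyperplane $x_i=y_j$. The only divisor in the
recursion that vanishes there is the one for the monomial $\theta_i\theta_j'$, whose
coefficient is $(\mathsf b_j'-\mathsf b_i)/(x_i-y_j)$. So $S$ has a simple pole along
the hyperplane. From the definition of $\delta$ and from (\ref{eq:beta}) we have
$$
\beta_n[b](\theta_if)=\theta_i\,\beta_n[b+\varphi(\,\cdot\,-x_i)]f,
$$
where the operator on the right is formed without the index $i$. Taking residues in
(\ref{eq:S}) therefore gives
\begin{equation}
\label{eq:residue}
\lim_{x_i\to y_j}(x_i-y_j)\,S=(\mathsf b_j'-\mathsf b_i)\,\theta_i\theta_j'\,S^-.
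\end{equation}
Here $S^-$ is the universal expression in the remaining variables, with $b$ replaced
by $b+\varphi(\,\cdot\,-x_i)$.

Now let $x$ and $y$ be solutions, numbered so that $x_i=y_i$ for $i\le m$ and there
is no other coincidence. Near this point substitute
$\mathsf b_i'=\mathsf b_i+(y_i-x_i)\gamma_i$ for $i\le m$. By (\ref{eq:residue}), the
top coefficient of $S$ becomes regular. Its value at the given point is a polynomial
$Z(\gamma_1,\dots,\gamma_m)$, and $\la\psi(x),\psi(y)\ra$ is the value of $Z$ at
$\gamma_i=\frac{db}{dx}(x_i)$. Let $J(\gamma)$ be the matrix with entries
$$
J_{il}=\frac{d\varphi}{dx}(x_i-x_l)\quad(i\ne l),\qquad
J_{ii}=-\gamma_i-\sum_{l\ne i}J_{il}.
$$
We claim that $Z=0$ if $m<w$, and $Z=\det J$ if $m=w$. We prove this by induction on
$w$, for arbitrary values $\mathsf b,\mathsf b'$ that satisfy (\ref{eq:bethe}) and
agree at the common points. The case $w=0$ is trivial.

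By (\ref{eq:residue}), $\partial Z/\partial\gamma_i$ is minus the corresponding
polynomial for $w-1$ variables, in which $b$ is replaced by
$b+\varphi(\,\cdot\,-x_i)$ and $\gamma_l$ by $\gamma_l+J_{li}$. The reduced data
again satisfy (\ref{eq:bethe}). By induction, the two sides of the claim have the
same partial derivatives.

It remains to compare them at $\gamma=0$. There $\det J=0$, because its rows sum to
zero. Translate all $y_j$ by a small $e\ne0$ while keeping $\mathsf b$ and
$\mathsf b'$ fixed. This preserves (\ref{eq:bethe}) and the condition $\gamma=0$. By
(\ref{eq:onshell}), the top coefficient of the right-hand side of (\ref{eq:S})
vanishes. The top coefficient of the left-hand side is that of $S$ multiplied by
$|x|-|y|-we\ne0$. Letting $e\to0$ gives $Z(0)=0$.
\end{proof}

\section{The Burnside formula as a sum over critical points}
\label{sect:proof}

We have to show that the vectors $\psi(x)$ span the relevant eigenspaces. We begin
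with a limiting form of the equations.

\begin{lem}
\label{lem:hooks}
Let $\lambda$ be a partition whose boxes have contents $k_i$. There are positive
numbers $\rho_k$ for which the system
\begin{equation}
\label{eq:limit}
\frac{\delta_{k_i,0}}{y_i}+\sum_{l:\,|k_l-k_i|=1}\frac1{y_i-y_l}
-\sum_{l\ne i:\,k_l=k_i}\frac2{y_i-y_l}=\rho_{k_i}
\end{equation}
has a nondegenerate solution.
\end{lem}

\begin{proof}
Number the diagonal hooks of $\lambda$ from the smallest to the largest. Let $I_h$ be
the interval of contents of the $h$-th hook, and put $I_0=\emptyset$. If $k\in I_h$,
then $k-1$, $k$ and $k+1$ belong to every larger interval. Put $\rho_k=s^h$ for
$k\in I_h\setminus I_{h-1}$, and write $s^{-h}\eta_{h,k}$ for the variable of the box
of content $k$ in the $h$-th hook.

Divide the equation of this box by $s^h$ and let $s\to\infty$, with all $\eta$'s
nonzero. The contribution of a smaller hook tends to $0$. That of a larger hook tends
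to $(1-2+1)/\eta_{h,k}=0$. So the hooks decouple, and the limit is
$$
\frac{\delta_{k,0}}{\eta_{h,0}}+\sum_{k'=k\pm1\in I_h}\frac1{\eta_{h,k}-\eta_{h,k'}}
=\begin{cases}1,&k\in I_h\setminus I_{h-1},\\0,&k\in I_{h-1}.\end{cases}
$$
This is a triangular linear system in the reciprocals that occur. It gives
$1/\eta_{h,0}=|I_h\setminus I_{h-1}|$ and
$$
\frac1{\eta_{h,k}-\eta_{h,k-1}}=\#\{k'\in I_h\setminus I_{h-1}:k'\ge k\}\qquad(k>0),
$$
with the symmetric formula for $k<0$. These numbers are positive, since the endpoints
of $I_h$ are not in $I_{h-1}$. We get a nondegenerate solution with all
$\eta_{h,k}>0$. The rescaled equations are holomorphic in $1/s$ near it, so it
persists for large $s$.
\end{proof}

Fix a core $\kappa$ with $w\ge1$, and let $B_i^\kappa$ be the function $B_i$ formed
with the roots $a_1,\dots,a_p$ of $Q_\kappa$. Call the points $a_j+k$ with $k\in\bZ$
and $|k|<w$ the \emph{nodes}. There are fewer than $L=2d$ of them. For parameters
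$(t,m,\epsilon)\in\cP=\bC\times\bC^L\times\bC^\times$, consider
\begin{equation}
\label{eq:perturbed}
B_i^\kappa(x)=P(x_i),\qquad P(x)=t-\sum_{l=1}^L\frac{m_l}{x-l/\epsilon}.
\end{equation}
The admissible nondegenerate solutions form a variety that is \'etale over $\cP$. It
is finite over a dense Zariski open subset $\cP^\circ$.

A $p$-tuple of partitions with $w$ boxes determines a point $x^0\in\bC^w$, in which a
box of content $k$ on the $j$-th runner gives the coordinate $a_j+k$. Different
tuples give different multisets of nodes. We show that each tuple accounts for a
solution near its point $x^0$.

Fix $\epsilon_0>0$ so small that the points $l/\epsilon$ have distance more than $1$
from the nodes for $0<|\epsilon|<2\epsilon_0$. Cauchy matrices are invertible. So for
each tuple there is a function $P_0$ of the form (\ref{eq:perturbed}), with
$\epsilon=\epsilon_0$, that is positive at all nodes and takes on each runner the
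values $\rho_k$ of Lemma~\ref{lem:hooks}. Put $P=sP_0$ and $x_i=x_i^0+y_i/s$, and
divide (\ref{eq:perturbed}) by $s$. As $s\to\infty$ we obtain the systems
(\ref{eq:limit}) of the $p$ partitions. Hence for large $s$ there is an admissible
nondegenerate solution close to $x^0$.

Choose $0<\varrho<1/(2p)$ such that each $P_0$ has positive real part on the closed
discs of radius $\varrho$ about the nodes. We claim that there is an $R>0$ with the
following property: if $\operatorname{Re}P>R$ on these discs, then no solution
satisfies $\max_i|x_i-x_i^0|=\varrho$.

Suppose not. Then there is a sequence of such solutions with
$\min\operatorname{Re}P\to\infty$ and $x_i-x_i^0\to e_i$. Take a value $e$ among the
$e_i$ with $|e|=\varrho$, and add the equations with $e_i=e$. The terms
$\varphi(x_i-x_l)$ with $e_l=e$ cancel in pairs, since $\varphi$ is odd. The other
terms on the left stay bounded, because the nodes lie in $\frac1p\bZ$ while $|e|$ and
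$|e-e_l|$ lie strictly between $0$ and $1/p$. The right side is unbounded. This
contradiction proves the claim.

Let $\cU\subset\cP$ be the open set on which $|\epsilon|<2\epsilon_0$ and
$\operatorname{Re}P>R$ on the discs. Its slice at each $\epsilon$ is convex and
contains $(t,m)=(R+1,0)$. So $\cU$ is connected, and so is $\cU\cap\cP^\circ$. By the
claim, the number of solutions in the polydisc of radius $\varrho$ about $x^0$ is
constant on $\cU\cap\cP^\circ$. We have seen that it is positive near $sP_0$.
Therefore, \emph{at every point of $\cU\cap\cP^\circ$ there are at least
$\dim\cF_w(\kappa)$ nondegenerate solutions, distinct up to permutation, with all
coordinates in the discs.}

Vectors of positive integers are Zariski dense in $\bC^L$. We may thus fix such a
vector $m$ for which the plane of pairs $(t,\epsilon)$ meets $\cP^\circ$, for each of
the finitely many cores involved. Define
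$$
U(x)=\prod_{l=1}^L(l-x)^{m_l}.
$$
Then (\ref{eq:perturbed}) is the critical point equation of $\Phi_{t,\epsilon}$. For
$t,\epsilon>0$, let $a$ be the list of roots of $Q_\kappa(x)U(\epsilon x)$ with
multiplicities, and consider the real symmetric operator
$$
M_{t,\epsilon}=H+t^{-1}\Omega\qquad\text{on }\cF_w(a).
$$
We regard $\cF_w(\kappa)$ as the subspace in which the additional runners carry no
boxes. The vector $\Psi(x)$ is a tensor product over the runners, and each factor has
vacuum coefficient $1$. So the component of $\psi(x)$ in $\cF_w(\kappa)$ is the vector
that defines $\chi^{\kappa,x}$.

We use an elementary fact. Let $A$ and $B\ge0$ be real symmetric matrices. As
$s\to+\infty$, exactly $\dim\ker B$ eigenvalues of $A+sB$ stay bounded, and the others
tend to $+\infty$. The bounded part of the spectral decomposition converges to that of
the compression of $A$ to $\ker B$. In $M_{t,\epsilon}$ the coefficient of
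$1/\epsilon$ is nonnegative, with kernel $\cF_w(\kappa)$, and the compression to this
kernel is the operator $H+t^{-1}\Omega$ of $\cF_w(\kappa)$. A second application, with
$B=\Omega$ and $t\to0^+$, leads to the compression of $H$ to $\ker\Omega$.

Put $C_{t,\epsilon}=c(\kappa)+p^2M_{t,\epsilon}$, and let $\bp_\mu^\kappa$ be the
component of $\bp_\mu$ in $\cF(\kappa)$. Let $f(c)=c^r$ for $|c|\le d^2$, and
$f(c)=0$ otherwise. In degree $d$ the eigenvalues of $K_p$ have absolute value at most
$\binom d2<d^2$. So (\ref{eq:blocks}) gives
\begin{equation}
\label{eq:freeze}
\lim_{t\to0^+}\lim_{\epsilon\to0^+}
\la\bp_\mu^\kappa,f(C_{t,\epsilon})\,\bp_\nu^\kappa\ra
=\la\bp_\mu^\kappa,K_p^{\,r}\,\bp_\nu^\kappa\ra .
\end{equation}

Now form $G(Y)=\prod_x(Y-|x|)$, the product over all critical points of
$\Phi_{t,\epsilon}(\kappa,\cdot)$ for generic $(t,\epsilon)$. Its coefficients are
rational functions of $(t,\epsilon)$. By Propositions~\ref{prop:eigen}
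and~\ref{prop:norm}, the $\psi(x)$ are pairwise orthogonal eigenvectors of
$M_{t,\epsilon}$, and $\la\psi(x),\psi(x)\ra=\Hess\Phi_{t,\epsilon}\ne0$. They are
therefore linearly independent, and
$$
\det(Y-M_{t,\epsilon})=G(Y)\,G_1(Y),\qquad G_1\in\bC(t,\epsilon)[Y].
$$

Take a generic real $t>R$. For small $\epsilon$ the parameters lie in
$\cU\cap\cP^\circ$, so $G$ has at least $\dim\cF_w(\kappa)$ bounded roots. Hence all
roots of $G_1$ tend to infinity as $\epsilon\to0^+$. Equivalently, the coefficients of
$G_1(Y)/G_1(0)-1$ vanish at $\epsilon=0$. The order of a rational function of
$(t,\epsilon)$ at $\epsilon=0$ is the same for all but finitely many $t$. So the roots
of $G_1$ tend to infinity for all but finitely many $t$, and in particular for all
small $t>0$.

For such $t$ and small $\epsilon$, every eigenspace of $C_{t,\epsilon}$ with
eigenvalue in $[-d^2,d^2]$ thus has an orthogonal basis of vectors $\psi(x)$.
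Consequently
$$
\la\bp_\mu^\kappa,f(C_{t,\epsilon})\,\bp_\nu^\kappa\ra
=\sum_{x:\,|c(\kappa,x)|\le d^2}
\frac{\chi^{\kappa,x}(\mu)\,\chi^{\kappa,x}(\nu)\,c(\kappa,x)^r}
{\Hess\Phi_{t,\epsilon}(\kappa,x)} .
$$
For a core with $w=0$, the function $s_\kappa$ lies in $\Lambda'$ and contributes its
term of (\ref{eq:burnside}). Summing over $\kappa$ and using (\ref{eq:freeze}) and
Proposition~\ref{prop:caj}, we obtain (\ref{eq:main}).

Finally, let $t=\epsilon=0$. By Propositions~\ref{prop:eigen} and~\ref{prop:norm},
the critical points of the functions $\log\dim(\kappa,\cdot)$ give pairwise orthogonal
eigenvectors of $K_p$, of nonzero square, in the degree $d$ part of $\Lambda'$. Their
number is at most the number of tame partitions of $d$. If equality holds they form a
basis, and the expansion of Proposition~\ref{prop:caj} in this basis is
(\ref{eq:main}) without the limits. This completes the proof of
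Theorem~\ref{thm:main}.

\section{Examples and the Lambert curve}
\label{sect:examples}

For $w=1$ the critical points are the $p-1$ simple real roots of $Q_\kappa'$, and
$\ker\Omega$ has dimension $p-1$ in $\cF_1(\kappa)$. So no perturbation is needed when
$d<2p$. For $d=p$ and $\mu=\nu=(1^p)$, the empty core contributes minus the sum of the
residues of
$$
\frac{(p^2x)^r\,dx}{p^{2p}\,Q_\emptyset(x)\,Q_\emptyset'(x)}
$$
at the roots of $Q_\emptyset'$. The residues at the roots of $Q_\emptyset$ are the
terms of the hooks in (\ref{eq:burnside}). Hence $h^{(p)}_r-h_r$ is the residue at
infinity. For $r=2p-2$ it equals $-p^{2p-5}$. When $p=3$, this leaves one of the four
complex cubic rational functions with given branch points, in agreement with \cite{BO}.

The first case with two ribbons is $p=3$, $d=6$. The cores are $(4,2)$, $(2,2,1,1)$
and $\emptyset$. The first two have dimension $9$ and content $\pm5$. For the empty
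core $Q_\emptyset=x^3-x/9$, and there are five critical points:
$$
(c,\ 9x_1x_2)=\Big(0,-\frac{11}6\Big),\qquad
\Big(\pm\sqrt{21},-\frac23\Big),\qquad\Big(\pm\sqrt{57},\frac43\Big).
$$
There are seven tame partitions of $6$, so again no perturbation is needed. The weight
$(\dim/6!)^2/\Hess\log\dim$ is $1/4032$ at $c=\pm\sqrt{21}$ and $1/43776$ at
$c=\pm\sqrt{57}$. This gives (\ref{eq:example}).

We end with the curve on which the Laplace transform of \cite{MZ} is built. From here
on $x$ is a single variable. The generating function of polynomial covers is
$$
y(x)=\sum_{p\nmid d}y_dx^d,\qquad
y_d=\frac{d}{(d-1)!}\,h^{(p)}_{d-1}\big((1^d),(d)\big).
$$
Its complex counterpart is the Lambert curve $x=ye^{-y}$. Let $\operatorname{sm}$ and
$\operatorname{cm}$ be Dixon's elliptic functions \cite{D}, defined by
$\operatorname{sm}'=\operatorname{cm}^2$, $\operatorname{cm}'=-\operatorname{sm}^2$,
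$\operatorname{sm}0=0$ and $\operatorname{cm}0=1$. They satisfy
$\operatorname{sm}^3+\operatorname{cm}^3=1$.

\begin{prop}
In characteristic $3$ the Lambert curve is
$$
x=\zeta\exp\left(-\int_0^\zeta\frac{s\,\operatorname{sm}s}{\operatorname{cm}^2s}\,ds\right),
\qquad
y=\zeta\,\frac{1+\operatorname{sm}\zeta}{\operatorname{cm}\zeta}.
$$
\end{prop}

\begin{proof}
Cutting off the last branch point of a polynomial cover, as in
Section~\ref{sect:CAJ}, leaves two polynomial covers by the Riemann--Hurwitz formula.
So $y_1=1$ and
$$
\frac{d-1}d\,y_d=\frac12\sum_{\alpha+\beta=d}y_\alpha y_\beta\qquad(p\nmid d),
$$
with $y_d=0$ for $p\mid d$. For $p=3$ write $y=A+B$, where $A$ and $B$ collect the
exponents congruent to $1$ and $2$ modulo $3$. With $D=x\frac d{dx}$, the recursion
reads $DA-A=B\,DB$ and $DB-B=A\,DA$. Equivalently,
$$
(1-AB)\,DA=A+B^2,\qquad(1-AB)\,DB=B+A^2 .
$$
The functions $A=\zeta/\operatorname{cm}\zeta$ and
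$B=\zeta\operatorname{sm}\zeta/\operatorname{cm}\zeta$ satisfy
$\zeta\frac{dA}{d\zeta}=A+B^2$ and $\zeta\frac{dB}{d\zeta}=B+A^2$. The stated $x$
satisfies $\zeta\frac{d\log x}{d\zeta}=1-AB$. As series in $x$, these functions have
exponents in the required classes, and $A=x+O(x^4)$. The recursion has only one such
solution.
\end{proof}

In degrees $4,5,7,8$ the proposition gives $1,4,100,860$ polynomial covers, in place
of the complex numbers $d^{d-3}$.

\begin{rem}
We do not know whether the perturbation in Theorem~\ref{thm:main} can be omitted for
all $p$ and $d$. The method does not treat characteristic $2$, where simple
ramification is wild, or covers with a third arbitrary profile.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BPR} M.~Baker, S.~Payne and J.~Rabinoff,
\emph{On the structure of non-Archimedean analytic curves},
Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem{BO} I.~I.~Bouw and B.~Osserman,
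\emph{Some $4$-point Hurwitz numbers in positive characteristic},
arXiv:0906.1793.

\bibitem{BT} U.~Brezner and M.~Temkin,
\emph{Lifting problem for minimally wild covers of Berkovich curves},
J. Algebraic Geom. \textbf{29} (2020), 123--166.

\bibitem{CJM} R.~Cavalieri, P.~Johnson and H.~Markwig,
\emph{Tropical Hurwitz numbers},
J. Algebraic Combin. \textbf{32} (2010), 241--265.

\bibitem{D} A.~C.~Dixon,
\emph{On the doubly periodic functions arising out of the curve
$x^3+y^3-3\alpha xy=1$},
Quart. J. Pure Appl. Math. \textbf{24} (1890), 167--233.

\bibitem{FJMM} B.~Feigin, M.~Jimbo, T.~Miwa and E.~Mukhin,
\emph{Finite type modules and Bethe ansatz for quantum toroidal $\mathfrak{gl}_1$},
Comm. Math. Phys. \textbf{356} (2017), 285--327.

\bibitem{F} W.~Fulton,
\emph{Hurwitz schemes and irreducibility of moduli of algebraic curves},
Ann. of Math. \textbf{90} (1969), 542--575.

\bibitem{GJ} I.~P.~Goulden and D.~M.~Jackson,
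\emph{Transitive factorisations into transpositions and holomorphic mappings on the
sphere},
Proc. Amer. Math. Soc. \textbf{125} (1997), 51--60.

\bibitem{H} A.~Hurwitz,
\emph{\"Uber Riemann'sche Fl\"achen mit gegebenen Verzweigungspunkten},
Math. Ann. \textbf{39} (1891), 1--60.

\bibitem{Ko} V.~E.~Korepin,
\emph{Calculation of norms of Bethe wave functions},
Comm. Math. Phys. \textbf{86} (1982), 391--418.

\bibitem{Kr} I.~M.~Krichever,
\emph{Methods of algebraic geometry in the theory of non-linear equations},
Russian Math. Surveys \textbf{32} (1977), no.~6, 185--213.

\bibitem{L} A.~V.~Litvinov,
\emph{On spectrum of ILW hierarchy in conformal field theory},
arXiv:1307.8094.

\bibitem{LV} A.~Litvinov and I.~Vilkoviskiy,
\emph{Liouville reflection operator, affine Yangian and Bethe ansatz},
arXiv:2007.00535.

\bibitem{Mac} I.~G.~Macdonald,
\emph{Symmetric functions and Hall polynomials},
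2nd ed., Oxford University Press, 1995.

\bibitem{MV} E.~Mukhin and A.~Varchenko,
\emph{Norm of a Bethe vector and the Hessian of the master function},
Compos. Math. \textbf{141} (2005), 1012--1028.

\bibitem{MZ} M.~Mulase and N.~Zhang,
\emph{Polynomial recursion formula for linear Hodge integrals},
Commun. Number Theory Phys. \textbf{4} (2010), 267--293.

\bibitem{OP} A.~Okounkov and R.~Pandharipande,
\emph{Gromov--Witten theory, Hurwitz theory, and completed cycles},
Ann. of Math. \textbf{163} (2006), 517--560.

\bibitem{Os} B.~Osserman,
\emph{Rational functions with given ramification in characteristic $p$},
Compos. Math. \textbf{142} (2006), 433--450.

\bibitem{T} M.~Temkin,
\emph{Metrization of differential pluriforms on Berkovich analytic spaces},
in: Nonarchimedean and tropical geometry, Springer, 2016; arXiv:1410.3079.

\bibitem{V} R.~Vakil,
\emph{Genus $0$ and $1$ Hurwitz numbers: recursions, formulas, and graph-theoretic
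interpretations},
Trans. Amer. Math. Soc. \textbf{353} (2001), 4025--4038.

\bibitem{W} S.~Wewers,
\emph{Three point covers with bad reduction},
J. Amer. Math. Soc. \textbf{16} (2003), 991--1032.

\end{thebibliography}

\end{document}
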